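\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Coker}{Coker}

\title{Linear subspaces of a smooth complete intersection and the threshold for the expected dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
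We show that the Fano scheme of $k$-planes on every smooth complex hypersurface of degree $d\geq 3$ in $\PP^n$ has the expected dimension if $n\geq\binom{d+k-1}{k}+\binom{d+k-2}{k-1}-1$.
For $k\geq 2$, the conclusion fails at $n=\binom{d+k-1}{k}-1$.
Hence, for fixed $k$, the optimal bound on $n$ is asymptotic to $d^k/k!$. It was previously known only up to a factor of $k+1$.
We prove the corresponding result for complete intersections of any codimension, and we show that the Fano scheme is integral, resp.\ normal, when the bound is raised by one, resp.\ two.
\end{abstract}

\tableofcontents

\section{Introduction}

All varieties are defined over $\CC$.
Let $X\subset\PP^n$ be a complete intersection of multidegree $\bd=(d_1,\dots,d_m)$ with $d_i\geq 2$, and let $F_k(X)$ be the Fano scheme of $k$-planes contained in $X$.
We write $s$ for the dimension of the singular locus of $X$, with $s=-1$ if $X$ is smooth.
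For $j\geq 0$ we set
\[
D_j:=\sum_{i=1}^m\binom{d_i+j-1}{j}.
\]
The scheme $F_k(X)$ is cut out in the Grassmannian by a section of a vector bundle of rank $\sum_i\binom{d_i+k}{k}=D_0+\dots+D_k$. Its expected dimension is therefore
\[
\delta_k:=(k+1)(n-k)-(D_0+\dots+D_k),
\]
where a negative value means that $F_k(X)$ is expected to be empty.
If $\bd\neq(2)$, a general $X$ behaves as expected \cite{DM}, but a special smooth $X$ may contain more $k$-planes.
We denote by $n_k(\bd)$ the least integer such that, for all $n\geq n_k(\bd)$, the Fano scheme of \emph{every} smooth $X\subset\PP^n$ of multidegree $\bd$ has the expected dimension.
Our main result bounds this threshold from above.

\begin{thm}[Theorems~\ref{thm:dim} and \ref{thm:irr}]\label{intro:main}
Let $k\geq 2$ and $\bd\neq(2)$.
\begin{enumerate}
\item[(i)] If $n\geq D_k+D_{k-1}+s$, then $F_k(X)$ is non-empty of pure dimension $\delta_k$.
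\item[(ii)] Suppose that $X$ is smooth. Then $F_k(X)$ is integral if $n\geq D_k+D_{k-1}$, and it is normal if $n\geq D_k+D_{k-1}+1$.
\end{enumerate}
\end{thm}

For hypersurfaces, the finiteness of $n_k(d)$ is due to Harris--Mazur--Pandharipande~\cite{HMP}.
The case of lines is the de Jong--Debarre conjecture $n_1(d)\leq d$, which was recently proved by Yu~\cite{Yu}.
For $k\geq 2$, Beheshti--Riedl~\cite{BR} obtained the expected dimension for $n\geq 2D_k+k-2$ and the irreducibility for $n\geq 2D_k+k$.
From hypersurfaces containing a linear space of half their dimension, they also obtained a lower bound of about $\frac{2}{k+1}\binom{d+k}{k}$.
Their two bounds differ by a factor tending to $k+1$ as $d\to\infty$, and they left the optimal bound as an open problem.
Mishra~\cite{Mi} has treated fields of characteristic greater than $d$, in a more restrictive range of $n$.

Together with an example, Theorem~\ref{intro:main} solves this problem asymptotically, in any codimension.

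\begin{cor}[Corollary~\ref{cor:threshold}]\label{intro:threshold}
Let $k\geq 2$ and $d:=\min_i d_i\geq 3$. Then we have
\[
D_k-k(m-1)\leq n_k(\bd)\leq D_k+D_{k-1}-1,
\qquad\text{and hence}\qquad
\left|\frac{n_k(\bd)}{D_k}-1\right|<\frac{k}{d+k-1}.
\]
In particular, for hypersurfaces and fixed $k$, we have $n_k(d)=d^k/k!+O(d^{k-1})$.
\end{cor}

For instance, the threshold for planes on hypersurfaces lies between $\binom{d+1}{2}$ and $\binom{d+1}{2}+d-1$, while the results of \cite{BR} place it between about $d^2/3$ and $d^2+d$.

\begin{rem}
We do not determine the exact value of $n_k(\bd)$.
Theorem~\ref{intro:main} improves the bounds of \cite{BR} for all $d\geq 3$ and $k\geq 2$, but our upper and lower bounds have the same leading term only when $k$ is small compared with $d$.
Remark~\ref{rem:loss} explains where the term $D_{k-1}$ comes from.
\end{rem}

Theorem~\ref{intro:main} is derived from an inequality for arbitrary families of $k$-planes.
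Let $B\subset F_k(X)$ be an irreducible closed subset, and let $B_j$ be the variety of $j$-planes contained in some member of $B$.
We define integers $c_0,\dots,c_k$ by requiring that $B_j$ have codimension $c_0+\dots+c_j$ in the Grassmannian.
The expected value of $c_j$ is $D_j$.

\begin{thm}[Theorem~\ref{thm:ineq}]\label{intro:ineq}
Let $0\leq j<k$ and suppose that $n-s\geq 2D_j-2$. Then we have
\[
c_{j+1}-c_j\geq D_{j+1}-D_j\qquad\text{or}\qquad c_{j+1}+c_j\geq n-s.
\]
\end{thm}

\begin{rem}
If $X$ is a smooth hypersurface and $j=0$, this says that $\dim B_1\leq\max\{2\dim B_0-d-1,\,n-3\}$, which is the theorem of Yu~\cite{Yu}.
\end{rem}

To prove Theorem~\ref{intro:ineq}, we fix a general $\Gamma\in B_{j-1}$.
The $j$-planes on $X$ containing $\Gamma$ form the zero locus of $D_j$ forms in $\PP^{n-j}$, and the $(j+1)$-planes containing $\Gamma$ are the lines on it.
This zero locus may be singular even if $X$ is smooth, because $\Gamma$ need not be general in $F_{j-1}(X)$.
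We therefore bound families of lines on the zero locus of several forms in terms of its singular locus (Proposition~\ref{prop:lines}), by applying the Kawamata--Viehweg vanishing theorem on a cone of lines.
Then we show that, in our situation, the dimension of the singular locus has a bound which does not involve $n$ (Lemma~\ref{lem:deg}).

\section{Families of lines on a projective variety}

In this section, $W$ is a vector space of dimension $N+1$, $\PP^N=\PP(W)$ is the space of its one-dimensional subspaces, and $Y\subset\PP^N$ is an irreducible closed subvariety of dimension $y$.
The empty set has dimension $-1$.

\subsection{The Gauss map along a line}

The Gauss map $\gamma$ sends a smooth point $x\in Y$ to the affine tangent space $\wh T_xY\subset W$, regarded as a point of the Grassmannian of $(y+1)$-dimensional subspaces of $W$.
If a line $\ell\subset Y$ meets the smooth locus of $Y$, then $\gamma|_\ell$ extends to a morphism on $\ell$.
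The degree of the pullback of the universal quotient bundle by this morphism will be called the \emph{Gauss degree} of $\ell$.

By a \emph{covering family} we mean an irreducible closed subvariety $\calF$ of the Grassmannian of lines such that the union of its members is $Y$.
We write
\[
\dim\calF=y-1+p,
\]
so that the members through a general point of $Y$ form a family of dimension $p$.
The following is a standard computation.

\begin{lem}\label{lem:gauss}
The Gauss degree of a general member of $\calF$ is at most $y-1-p$.
\end{lem}

\begin{proof}
Let $\ell=\PP(L)$ be a general member, and let $T\subset\Hom(L,W/L)$ be the tangent space of $\calF$ at $\ell$.
Let $\mathcal I$ and $\mathcal K$ be the image and the kernel of the evaluation map
\[
T\otimes\calO_\ell(-1)\longrightarrow (W/L)\otimes\calO_\ell .
\]
By generic smoothness of the map from the universal line to $Y$, the fiber of $\mathcal I$ at a general point $x\in\ell$ is $\wh T_xY/L$.
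Therefore $\mathcal K$ has rank $p$, and the pullback of the universal quotient bundle is the quotient of $(W/L)\otimes\calO_\ell$ by the saturation of $\mathcal I$.
Thus the Gauss degree is at most $-\deg\mathcal I$.

Since $T$ injects into $\Hom(L,W/L)$, we have $H^0(\ell,\mathcal K(1))=0$.
So $\mathcal K$ is a sum of $p$ line bundles of degree at most $-2$, and we obtain
\[
-\deg\mathcal I=(y-1+p)+\deg\mathcal K\leq y-1-p. \qedhere
\]
\end{proof}

\subsection{A vanishing lemma}

The next lemma combines a complex of Eagon--Northcott type with a vanishing theorem, in the spirit of the effective Nullstellensatz of Ein--Lazarsfeld~\cite{EL}.
We use the Kawamata--Viehweg theorem in the following form (Theorem~4.3.1 of \cite{Laz}): if $H$ is a nef and big line bundle on a smooth irreducible projective variety $Z$, then $H^i(Z,H^{-1})=0$ for $i<\dim Z$.

\begin{lem}\label{lem:vanish}
Let $H$ be a nef and big line bundle on a smooth irreducible projective variety $Z$, and let $E=H^{a_1}\oplus\dots\oplus H^{a_r}$ with $a_1,\dots,a_r\geq 0$.
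Let $Q$ be a globally generated vector bundle of rank $r+t$ with a surjection $Q\to E$.
If $t<\dim Z$, then we have
\[
\Hom(\det Q,H^{e})=0\qquad\text{for all } e<a_1+\dots+a_r.
\]
\end{lem}

\begin{proof}
For any vector bundle $G$ of rank $r+t$ with a morphism $G\to E$, the dual morphism $E^*\to G^*$ defines a Koszul complex
\[
C(G):\quad S^tE^*\to S^{t-1}E^*\otimes G^*\to\dots\to E^*\otimes\textstyle\bigwedge^{t-1}G^*\to\bigwedge^tG^*,
\]
which we place in degrees $-t,\dots,0$.
The wedge product with $\det E^*\to\bigwedge^rG^*$ gives a morphism $\bigwedge^tG^*\to\det G^*\otimes\det E$.
It vanishes on the image of the preceding term because $\bigwedge^{r+1}E^*=0$.
So we have a morphism of complexes
\[
\varepsilon_G\colon C(G)\longrightarrow\det G^*\otimes\det E,
\]
which is contravariantly functorial in the bundle $G$ over $E$.
If $G\to E$ is surjective with kernel $K$, then $C(G)$ is the usual resolution of $\bigwedge^tK^*=\det G^*\otimes\det E$, and $\varepsilon_G$ is a quasi-isomorphism.

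We choose $r+t$ sections of $Q$ which form a basis at one point.
They define a morphism $G:=\calO_Z^{\,r+t}\to Q$, which we compose with $Q\to E$.
We get a commutative diagram
\[
\begin{array}{ccc}
C(Q)&\longrightarrow&C(G)\\[2pt]
{\scriptstyle\varepsilon_Q}\big\downarrow\phantom{\scriptstyle\varepsilon_Q}&&\phantom{\scriptstyle\varepsilon_G}\big\downarrow{\scriptstyle\varepsilon_G}\\[2pt]
\det Q^*\otimes\det E&\longrightarrow&\det E,
\end{array}
\]
whose bottom arrow is non-zero and hence injective.
Set $a:=a_1+\dots+a_r-e>0$.
We tensor the diagram with $H^{-a}$ and take the hypercohomology in degree $0$.
Since $\varepsilon_Q$ is a quasi-isomorphism, the injection
\[
H^0(Z,\det Q^*\otimes H^e)\longrightarrow H^0(Z,H^e)
\]
factors through $\mathbb H^0(Z,C(G)\otimes H^{-a})$.
This last group has a filtration whose graded pieces are subquotients of
\[
H^i\big(Z,\;S^iE^*\otimes\textstyle\bigwedge^{t-i}G^*\otimes H^{-a}\big)\qquad(0\leq i\leq t).
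\]
The bundles here are direct sums of negative powers of $H$, and $i\leq t<\dim Z$.
Hence all these groups vanish, and the assertion follows.
\end{proof}

\subsection{Lines on a zero locus with singularities}

Let $g_1,\dots,g_r$ ($r\geq 1$) be forms on $W$ of degrees $e_1,\dots,e_r\geq 1$ which vanish on $Y$.
We denote by $\Sigma\subset Y$ the closed set of points at which $dg_1,\dots,dg_r$ are linearly dependent.

\begin{prop}\label{prop:lines}
Suppose that $\Sigma\neq Y$ and that $Y$ has a covering family $\calF$ of dimension $y-1+p$.
Then we have
\[
y-1-p\geq\sum_{a=1}^r(e_a-1)\qquad\text{or}\qquad p\leq N-y-r+\dim\Sigma.
\]
\end{prop}

For one equation defining a smooth hypersurface, this is Yu's inequality \cite{Yu}.
The idea of looking for an obstruction on the variety of lines through a general point of $Y$ appears in Landsberg--Tommasi~\cite{LT}.

\begin{proof}
We set $t:=N-y-r$. At a general point of $Y$ the $dg_a$ are independent conormal vectors of $Y$, so $t\geq 0$.
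We assume that the second inequality fails, i.e.\ $p-t>\dim\Sigma$, and prove the first one.

Take a general point $o\in Y$.
It is a smooth point of $Y$ outside $\Sigma$.
The members of $\calF$ through $o$ form a closed subset of the space $\PP^{N-1}$ of all lines through $o$.
This subset has a component $\calF_o$ of dimension $p$ whose general member satisfies the bound of Lemma~\ref{lem:gauss}.
The lines through $o$ which meet $\Sigma$ form a closed subset of $\PP^{N-1}$ of dimension at most $\dim\Sigma$.
We cut $\calF_o$ by $p-t$ general hyperplanes and take an irreducible component $T$ of the intersection.
Then $\dim T=t$, no member of $T$ meets $\Sigma$, and the Gauss degree $e$ of a general member of $T$ satisfies
\begin{equation}\label{eq:e}
e\leq y-1-p.
\end{equation}

Let $T'\to T$ be a resolution of singularities, $\pi\colon P\to T'$ the pullback of the universal line, and $u\colon P\to Y\setminus\Sigma$ the natural morphism.
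The morphism $u$ is birational onto a cone with vertex $o$, and it contracts a section $P_0$ of $\pi$ to $o$.
The rational map $\gamma\circ u$ is defined outside a closed subset of codimension at least two, which meets neither $P_0$ nor a general fiber of $\pi$.
Since $P$ is smooth, the pullback of the Pl\"ucker line bundle extends to a line bundle $M$ on $P$, and the Pl\"ucker coordinates extend to sections of $M$.
We can write $M\simeq u^*\calO(e)\otimes\pi^*A$ for a line bundle $A$ on $T'$.
Both $u$ and $\gamma\circ u$ are constant on $P_0$, so $A$ is trivial.
Thus we have $M\simeq u^*\calO(e)$.

Let $Z\to P$ be a birational morphism from a smooth projective variety on which $\gamma\circ u$ becomes a morphism.
We denote by $H$ the pullback of $\calO_{\PP^N}(1)$ to $Z$, and by $Q$ the pullback of the universal quotient bundle.
Then $\dim Z=t+1$, the line bundle $H$ is nef and big, and $Q$ is a quotient of $W\otimes\calO_Z$ of rank $N-y=r+t$.
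The Pl\"ucker coordinates generate a subsheaf of $H^e$ isomorphic to $\det Q$. In particular, we have
\begin{equation}\label{eq:hom}
\Hom(\det Q,H^e)\neq 0.
\end{equation}

The differentials $dg_1,\dots,dg_r$ define a morphism
\[
W\otimes\calO_Z\longrightarrow E:=\bigoplus_{a=1}^rH^{e_a-1}.
\]
It is surjective because the image of $Z$ in $Y$ does not meet $\Sigma$.
It annihilates the affine tangent spaces of $Y$. Hence it vanishes on the kernel of $W\otimes\calO_Z\to Q$ over a dense open subset, and therefore everywhere.
So we get a surjection $Q\to E$.
By Lemma~\ref{lem:vanish} and (\ref{eq:hom}), we have $e\geq\sum_a(e_a-1)$.
Together with (\ref{eq:e}), this gives the first inequality.
\end{proof}

\section{Families of linear subspaces on a complete intersection}

From now on, $\PP^n=\PP(V)$, and $X\subset\PP^n$ is a complete intersection defined by forms $f_1,\dots,f_m$ of degrees $d_1,\dots,d_m\geq 2$.
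Its singular locus $\Sing X$, of dimension $s$, is the set of points of $X$ at which $df_1,\dots,df_m$ are linearly dependent.
For a $j$-plane $\Pi\subset\PP^n$, we write $\wh\Pi\subset V$ for the corresponding subspace.
The empty set is regarded as the unique $(-1)$-plane.
Note that $D_0=m$, $D_{j+1}>D_j$ and $D_j\geq j+1$.

\subsection{The codimensions associated with a family}

Let $\GG(j,n)$ be the Grassmannian of $j$-planes, and let $B\subset F_k(X)$ be an irreducible closed subset.

\begin{defi}
For $-1\leq j\leq k$, we define $B_j\subset\GG(j,n)$ as the set of $j$-planes contained in some member of $B$.
For $0\leq j\leq k$, we set
\[
c_j:=\codim(B_j,\GG(j,n))-\codim(B_{j-1},\GG(j-1,n)).
\]
For $\Gamma\in B_{j-1}$, we set $B_j(\Gamma):=\{\Pi\in B_j\mid\Pi\supset\Gamma\}\subset\PP(V/\wh\Gamma)\simeq\PP^{n-j}$.
\end{defi}

Each $B_j$ is irreducible and closed, since it is the image of a Grassmann bundle over $B$.
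The pairs $\Gamma\subset\Pi$ with $\Pi\in B_j$ and $\dim\Gamma=j-1$ form a $\PP^j$-bundle over $B_j$, which maps onto $B_{j-1}$ with fibers $B_j(\Gamma)$.
Therefore, every component of $B_j(\Gamma)$ has dimension at least
\begin{equation}\label{eq:fiber}
\dim B_j+j-\dim B_{j-1}=n-j-c_j,
\end{equation}
and equality holds if $\Gamma$ is general.

\subsection{Degenerate subspaces}

\begin{defi}
For a $j$-plane $\Pi\subset X$ ($j\geq 0$), we consider the linear map
\[
\mu_\Pi\colon V\longrightarrow\bigoplus_{i=1}^mS^{d_i-1}\wh\Pi^*,\qquad u\longmapsto\big(\partial_uf_i|_{\wh\Pi}\big)_i,
\]
whose target has dimension $D_j$.
We say that $\Pi$ is \emph{degenerate} if $\mu_\Pi$ is not surjective.
\end{defi}

The degenerate $j$-planes form a closed subset of $F_j(X)$.
Since $\Pi\subset X$, the map $\mu_\Pi$ vanishes on $\wh\Pi$.
The Zariski tangent space of $F_j(X)$ at $\Pi$ is the kernel of
\begin{equation}\label{eq:tangent}
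\wh\Pi^*\otimes(V/\wh\Pi)\longrightarrow\bigoplus_iS^{d_i}\wh\Pi^*,\qquad x\otimes u\longmapsto x\,\mu_\Pi(u).
\end{equation}
If $\Pi$ is non-degenerate, this map is surjective, so $F_j(X)$ is smooth of dimension $\delta_j$ at $\Pi$.

\begin{lem}\label{lem:eq}
Let $j\geq 0$ and let $\Gamma\subset X$ be a $(j-1)$-plane.
The $j$-planes on $X$ containing $\Gamma$ are the common zeros in $\PP(V/\wh\Gamma)$ of $D_j$ forms, whose degrees are positive and add up to $D_{j+1}$.
The differentials of these forms at a common zero $\Pi$ are linearly dependent if and only if $\Pi$ is degenerate.
\end{lem}

\begin{proof}
Choose a decomposition $V=\wh\Gamma\oplus W$ and coordinates $w=(w_1,\dots,w_j)$ on $\wh\Gamma$.
Since $f_i$ vanishes on $\wh\Gamma$, we can write
\[
f_i(w+v)=\sum_{|I|\leq d_i-1}w^I\,g_{i,I}(v)\qquad(v\in W),
\]
where $g_{i,I}$ is a form of degree $d_i-|I|$, possibly zero.
The $j$-plane $\Pi$ with $\wh\Pi=\wh\Gamma\oplus\CC v$ lies on $X$ if and only if all the $g_{i,I}(v)$ vanish.
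For fixed $i$, there are $\binom{d_i+j-1}{j}$ indices $I$.
The sum $\sum_I(d_i-|I|)$ counts the monomials of degree at most $d_i-1$ in $j+1$ variables, so it equals $\binom{d_i+j}{j+1}$.
This proves the first assertion.
For $u\in W$ we have
\[
(\partial_uf_i)(w+zv)=\sum_Iw^Iz^{\,d_i-1-|I|}\,(\partial_ug_{i,I})(v).
\]
Hence $\mu_\Pi|_W$ is given by the Jacobian matrix of the $g_{i,I}$ at $v$.
As $\mu_\Pi$ vanishes on $\wh\Gamma$, the second assertion follows.
\end{proof}

The following lemma is a variant, for complete intersections, of the tangency estimate of Beheshti--Riedl (Lemma~2.1 and Section~3 of \cite{BR}).

\begin{lem}\label{lem:deg}
Let $0\leq j\leq k$ and let $\Gamma\in B_{j-1}$ be general.
Then the set of degenerate members of $B_j(\Gamma)$ has dimension at most $D_j-j-1+s$.
\end{lem}

\begin{proof}
We let the symmetric algebra of $V$ act on polynomials by differentiation.
By duality, a $j$-plane $\Pi\subset X$ is degenerate if and only if there is a non-zero $\beta=(\beta_i)\in\bigoplus_iS^{d_i-1}\wh\Pi$ such that
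\begin{equation}\label{eq:beta}
\sum_{i=1}^m\beta_i(\partial)f_i=0\quad\text{in }V^*.
\end{equation}
For a hyperplane $\Gamma$ of $\Pi$, we call the pair $(\Gamma,\Pi)$ \emph{good} if there are such a $\beta$ and an index $i_0$ with the following properties: $\beta_i=0$ whenever $d_i>d_{i_0}$, and the image of $\beta_{i_0}$ in $S^{d_{i_0}-1}(\wh\Pi/\wh\Gamma)$ is non-zero.
The latter condition means that $\beta_{i_0}$, viewed as a form on $\wh\Pi^*$, does not vanish at the equation of $\Gamma$.
Hence, if $\Pi$ is degenerate, the pair $(\Gamma,\Pi)$ is good for a general hyperplane $\Gamma$ of $\Pi$.

We claim that, for any fixed $\Gamma$, the set of $\Pi$ such that $(\Gamma,\Pi)$ is good has dimension at most $D_j-j-1+s$.
We may fix the index $i_0$.
For such a $\Pi$ and any $v\in\wh\Pi\setminus\wh\Gamma$, we write
\begin{equation}\label{eq:expand}
\beta_i=\sum_{l=0}^{d_i-1}b_{i,l}\,v^{\,d_i-1-l},\qquad b_{i,l}\in S^l\wh\Gamma.
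\end{equation}
After rescaling $\beta$, we have $b_{i_0,0}=1$.
After replacing $v$ by $v+b_{i_0,1}/(d_{i_0}-1)$, which has the same class in $V/\wh\Gamma$, we also have $b_{i_0,1}=0$.
The tuples $b=(b_{i,l})$ which satisfy these two conditions, and have $b_{i,l}=0$ for $d_i>d_{i_0}$, form an affine space of dimension at most $D_j-j-1$.

For such a tuple $b$, let $A_b$ be the set of $v\in V$ such that $f_1(v)=\dots=f_m(v)=0$ and the $\beta$ defined by (\ref{eq:expand}) satisfies (\ref{eq:beta}).
The left hand side of (\ref{eq:beta}) is then a $V^*$-valued polynomial in $v$ of degree at most $d_{i_0}-1$, and its part of degree $d_{i_0}-1$ is
\[
(d_{i_0}-1)!\sum_{d_i=d_{i_0}}b_{i,0}\,df_i(v).
\]
Since $b_{i_0,0}=1$, the points at infinity of $A_b$ lie in $\Sing X$. Thus we have $\dim A_b\leq s+1$, and the union of all the $A_b$ has dimension at most $D_j-j+s$.
The image of this union in $V/\wh\Gamma$ contains all non-zero vectors of $\wh\Pi/\wh\Gamma$ for each $\Pi$ under consideration.
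This proves the claim.

Now let $S$ be an irreducible component of the set of degenerate members of $B_j$, and let $I_S$ be the $\PP^j$-bundle of pairs $\Gamma\subset\Pi$ with $\Pi\in S$.
The good pairs form a dense constructible subset of $I_S$.
By the claim, we have
\[
\dim I_S\leq\dim B_{j-1}+D_j-j-1+s.
\]
Therefore the fiber of $I_S\to B_{j-1}$ over a general point has dimension at most $D_j-j-1+s$. Note that this number is at least $-1$, so the bound also holds when the fiber is empty.
\end{proof}

\subsection{The inequality between consecutive codimensions}

\begin{thm}\label{thm:ineq}
Let $0\leq j<k$ and suppose that $n-s\geq 2D_j-2$.
Then we have $c_{j+1}\geq c_j$, and
\[
c_{j+1}-c_j\geq D_{j+1}-D_j\qquad\text{or}\qquad c_{j+1}+c_j\geq n-s.
\]
\end{thm}

\begin{proof}
Take a general $\Gamma\in B_{j-1}$ and an irreducible component $Y$ of $B_j(\Gamma)\subset\PP^N$, where $N:=n-j$.
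By (\ref{eq:fiber}), its dimension is $y=N-c_j$.

Let $\Pi$ be a point of $Y$ which lies on no other component of $B_j(\Gamma)$.
Each $\Lambda\in B_{j+1}(\Pi)$ defines a line $\PP(\wh\Lambda/\wh\Gamma)\subset\PP^N$ through $\Pi$.
This line is contained in $B_j(\Gamma)$, and hence in $Y$.
By (\ref{eq:fiber}) for $j+1$, these lines form a family of dimension at least $N-1-c_{j+1}$.
Consequently, $Y$ has a covering family of dimension $y-1+p$ with
\begin{equation}\label{eq:p}
p\geq N-1-c_{j+1}.
\end{equation}
Since $p\leq y-1$, we obtain $c_{j+1}\geq c_j$.

We consider the $r:=D_j$ forms of Lemma~\ref{lem:eq}. They vanish on $Y$.
By Lemmas~\ref{lem:eq} and \ref{lem:deg}, the set $\Sigma\subset Y$ where their differentials are dependent satisfies
\begin{equation}\label{eq:sigma}
\dim\Sigma\leq D_j-j-1+s.
\end{equation}
If $\Sigma=Y$, then (\ref{eq:sigma}) gives $c_j\geq n-s+1-D_j$.
By the assumption on $n$, we get $c_{j+1}+c_j\geq 2c_j\geq n-s$.

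If $\Sigma\neq Y$, we apply Proposition~\ref{prop:lines}.
If its first inequality holds, then (\ref{eq:p}) and Lemma~\ref{lem:eq} give
\[
c_{j+1}-c_j\geq y-1-p\geq D_{j+1}-D_j.
\]
If the second one holds, then (\ref{eq:p}) and (\ref{eq:sigma}) give
\[
n-j-1-c_{j+1}\leq p\leq c_j-D_j+\dim\Sigma\leq c_j-j-1+s,
\]
that is, $c_{j+1}+c_j\geq n-s$.
\end{proof}

\begin{rem}
Neither inequality can be improved.
The first one is an equality if every $B_j$ has the expected dimension.
If a smooth hypersurface in $\PP^{2h+1}$ contains an $h$-plane and $B$ is the family of all $k$-planes in it, then $c_j=h+1$ for all $j$. In this case the first inequality fails and the second one is an equality.
\end{rem}

\section{The Fano scheme of a complete intersection}

\subsection{The dimension}

\begin{prop}\label{prop:bound}
Let $k\geq 1$ and $a\geq 0$, and suppose that $n-s\geq D_k+D_{k-1}+a$.
Then every irreducible closed subset $B\subset F_k(X)$ satisfies $\dim B\leq\delta_k$.
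If moreover $\dim B_{k-1}<\delta_{k-1}$, then we have $\dim B\leq\delta_k-\min\{a,2\}$.
\end{prop}

\begin{proof}
We set $\epsilon_j:=c_j-D_j$, so that
\[
\delta_j-\dim B_j=\epsilon_0+\dots+\epsilon_j.
\]
Since $B_0\subset X$, we have $\epsilon_0\geq 0$.
The hypothesis of Theorem~\ref{thm:ineq} holds for all $j<k$.

If $j+1\leq k-1$, the theorem shows that either $\epsilon_{j+1}\geq\epsilon_j$ or
\[
2c_{j+1}\geq c_{j+1}+c_j\geq n-s>2D_{j+1}.
\]
In the latter case we have $\epsilon_{j+1}>0$.
By induction, $\epsilon_0,\dots,\epsilon_{k-1}$ are non-negative, and if one of them is positive, then so is $\epsilon_{k-1}$.

For $j+1=k$, the theorem shows that $\epsilon_k\geq\epsilon_{k-1}$ or $\epsilon_k+\epsilon_{k-1}\geq a$.
Hence we have
\[
\delta_k-\dim B\geq\epsilon_{k-1}+\epsilon_k\geq\min\{a,\,2\epsilon_{k-1}\}.
\]
The right hand side is non-negative. If $\dim B_{k-1}<\delta_{k-1}$, then $\epsilon_{k-1}\geq 1$, and the right hand side is at least $\min\{a,2\}$.
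\end{proof}

For $k\geq 2$ and $\bd\neq(2)$, we have
\begin{equation}\label{eq:D}
D_{k-1}\geq k+1,
\end{equation}
because $D_{k-1}\geq 2k$ if $m\geq 2$, and $D_{k-1}\geq\binom{k+1}{2}$ if some $d_i\geq 3$.

\begin{thm}\label{thm:dim}
Let $k\geq 2$, $\bd\neq(2)$ and $n\geq D_k+D_{k-1}+s$.
Then $F_k(X)$ is a non-empty local complete intersection of pure dimension $\delta_k$.
\end{thm}

\begin{proof}
By (\ref{eq:D}), we have $n-j\geq D_j$ for $0\leq j\leq k$.
By Lemma~\ref{lem:eq}, every $(j-1)$-plane on $X$ then lies in a $j$-plane on $X$, so $F_k(X)$ is non-empty.
The scheme $F_k(X)$ is locally defined by $D_0+\dots+D_k$ equations in $\GG(k,n)$, so each of its components has dimension at least $\delta_k$.
The opposite inequality is Proposition~\ref{prop:bound} with $a=0$.
\end{proof}

\begin{rem}\label{rem:loss}
The term $D_{k-1}$ in the bound comes from (\ref{eq:sigma}) for $j=k-1$.
If $\Sigma$ is empty at this step, the same computation gives $\epsilon_k\geq\epsilon_{k-1}$ or $\epsilon_k+\epsilon_{k-1}\geq n-k+1-D_k$.
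However, $\Sigma$ can be non-empty for a smooth $X$.
\end{rem}

\subsection{Irreducibility and normality}

In this subsection, $X$ is smooth.
The proof of the next lemma is a form of the regularity criterion of Bayer--Stillman~\cite{BS}.

\begin{lem}\label{lem:free}
Let $j\geq 1$ and let $B\subset F_j(X)$ be an irreducible closed subset.
Suppose that $B_{j-1}$ is an irreducible component of $F_{j-1}(X)$ whose general member is non-degenerate.
Then a general member of $B$ is non-degenerate.
\end{lem}

\begin{proof}
Let $\Lambda\in B$ be general, and let $\Pi$ be a general hyperplane of $\Lambda$.
We choose coordinates $x_1,\dots,x_j,z$ on $\wh\Lambda$ such that $\wh\Pi=\{z=0\}$.
We set $R:=\CC[x_1,\dots,x_j,z]$ and consider the graded module
\[
A:=\Coker\Big(\mu_\Lambda\colon V\otimes R\longrightarrow\bigoplus_{i=1}^mR(d_i-1)\Big).
\]
We have to show that $A_0=0$.

Since $\Pi$ is non-degenerate, we have $(A/zA)_0=0$.
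The module $A$ is generated in negative degrees, so $(A/zA)_1=0$ as well.
Thus $z\colon A_{-1}\to A_0$ and $z\colon A_0\to A_1$ are surjective.

Let us see that $z\colon A_0\to A_1$ is injective.
Suppose that $h\in\bigoplus_iR_{d_i-1}$ satisfies
\[
zh=z\mu_\Lambda(u_0)+\sum_{l=1}^jx_l\,\mu_\Lambda(u_l)
\]
for some $u_0,\dots,u_j\in V$.
Setting $z=0$, we see from (\ref{eq:tangent}) that $\sum_lx_l\otimes u_l$ defines a tangent vector of $F_{j-1}(X)$ at $\Pi$.
Near $\Pi$, the scheme $F_{j-1}(X)$ is smooth and coincides with $B_{j-1}$.
By generic smoothness, this tangent vector lifts to the variety of pairs $\Pi\subset\Lambda$ with $\Lambda\in B$.
The image of the lift in the tangent space of $B$ has the form $z\otimes u+\sum_lx_l\otimes u_l\in\wh\Lambda^*\otimes(V/\wh\Lambda)$ for some $u\in V$.
By (\ref{eq:tangent}) for $\Lambda$, we have $z\mu_\Lambda(u)+\sum_lx_l\mu_\Lambda(u_l)=0$.
Hence $h=\mu_\Lambda(u_0-u)$, which is zero in $A_0$.

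Therefore we can define endomorphisms $T_l:=z^{-1}x_l$ of $A_0$ for $1\leq l\leq j$.
Every element of $A_0$ has the form $zb$ with $b\in A_{-1}$, and we have
\[
T_l(zb)=x_lb,\qquad z\,T_{l'}T_l(zb)=x_{l'}x_lb.
\]
By the second equality, the $T_l$ commute.
Let $\theta_i\in A_0$ be the class of $z^{d_i-1}$ in the $i$-th summand.
By the first equality, the class of $(h_i)_i\in\bigoplus_iR_{d_i-1}$ in $A_0$ is $\sum_ih_i(T_1,\dots,T_j,1)\,\theta_i$.

Suppose that $A_0\neq 0$.
Then there are a non-zero linear form $\lambda$ on $A_0$ and $\tau\in\CC^j$ such that $\lambda\circ T_l=\tau_l\lambda$ for all $l$.
The value of $\lambda$ on the class of $(h_i)_i$ is $\sum_i\lambda(\theta_i)\,h_i(\tau,1)$.
In particular, the $\lambda(\theta_i)$ are not all zero.
Taking $(h_i)_i=\mu_\Lambda(u)$ for all $u\in V$, we find that $\sum_i\lambda(\theta_i)\,df_i$ vanishes at the point $(\tau,1)\in\wh\Lambda$.
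This contradicts the smoothness of $X$.
\end{proof}

\begin{thm}\label{thm:irr}
Let $X$ be smooth, $k\geq 2$ and $\bd\neq(2)$.
If $n\geq D_k+D_{k-1}$, then $F_k(X)$ is integral.
If $n\geq D_k+D_{k-1}+1$, then it is normal.
\end{thm}

\begin{proof}
Suppose that $n\geq D_k+D_{k-1}$.
By (\ref{eq:D}), we have $n-j-D_j\geq 1$ for $0\leq j\leq k$.
We show by induction on $j\leq k$ that $F_j(X)$ is irreducible of dimension $\delta_j$ and that its general member is non-degenerate.
This holds for $j=0$, since $X$ is a smooth complete intersection of positive dimension.

Let $j\geq 1$.
By Lemma~\ref{lem:free}, every irreducible component $S$ of the set of degenerate $j$-planes satisfies
\begin{equation}\label{eq:S}
S_{j-1}\neq F_{j-1}(X).
\end{equation}
Hence no $j$-plane on $X$ containing a general $\Gamma\in F_{j-1}(X)$ is degenerate.
By Lemma~\ref{lem:eq}, these $j$-planes form a smooth complete intersection of dimension $n-j-D_j\geq 1$ in $\PP^{n-j}$, which is irreducible.

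On the other hand, every irreducible component $B$ of $F_j(X)$ has dimension at least $\delta_j$.
By Proposition~\ref{prop:bound} for $j$-planes with $a=1$, we get $\dim B=\delta_j$ and $B_{j-1}=F_{j-1}(X)$.
Thus every component of the $\PP^j$-bundle of pairs $\Gamma\subset\Pi$ over $F_j(X)$ dominates $F_{j-1}(X)$, and the general fiber over $F_{j-1}(X)$ is irreducible.
It follows that $F_j(X)$ is irreducible.
As it contains a non-degenerate member, the induction step is proved.

In particular, $F_k(X)$ is irreducible and generically smooth.
It is Cohen--Macaulay by Theorem~\ref{thm:dim}, so it is integral.
If $n\geq D_k+D_{k-1}+1$, then (\ref{eq:S}) and Proposition~\ref{prop:bound} with $a=2$ show that the degenerate $k$-planes have codimension at least two in $F_k(X)$.
They include all the singular points of $F_k(X)$, and the normality follows from Serre's criterion.
\end{proof}

\subsection{Example: conical linear sections}

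Hypersurfaces with a conical hyperplane section are the classical source of large families of lines (see Section~3.1 of \cite{BR}).
We count the $k$-planes through the vertex in the same construction.
We use the following result of Debarre--Manivel (Th\'eor\`eme~2.1 of \cite{DM}): the common zero locus of any $m$ forms of degrees $d_1,\dots,d_m$ on $\PP^N$ contains a $j$-plane, provided that
\begin{equation}\label{eq:DM}
(j+1)(N-j)\geq D_0+\dots+D_j\qquad\text{and}\qquad N\geq 2j+m.
\end{equation}

\begin{prop}\label{prop:example}
Let $k\geq 2$, $d_1,\dots,d_m\geq 3$ and $n=D_k-k(m-1)-1$.
Then there is a smooth complete intersection $X\subset\PP^n$ of multidegree $\bd$ such that $F_k(X)$ is non-empty and $\dim F_k(X)>\delta_k$.
\end{prop}

\begin{proof}
Since $D_k\geq m\binom{k+2}{2}$ and $k\geq 2$, we have
\begin{equation}\label{eq:num}
n\geq m(k+2)+k-1\geq 2m+2k-1,\qquad \tfrac23D_k\geq m(k+1)+1.
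\end{equation}
We define $X$ by
\[
f_i:=x_0^{\,d_i-1}x_i+g_i(x_1,\dots,x_n)\qquad(1\leq i\leq m),
\]
where the $g_i$ are general forms of degrees $d_i$.
At the point $o=[1:0:\dots:0]$, the differentials $df_i=dx_i$ are independent.
At any other point, the values of the $f_i$ can be varied arbitrarily by varying the $g_i$.
By generic smoothness, $X$ is therefore a smooth complete intersection.

The linear section $X\cap\{x_1=\dots=x_m=0\}$ is a cone with vertex $o$ over the zero locus $X'\subset\PP^{n-m-1}$ of $m$ forms of degrees $d_1,\dots,d_m$.
By joining with $o$, we get an injection from $F_{k-1}(X')$ to $F_k(X)$.
The expected dimension of $F_{k-1}(X')$ is
\[
\delta':=k(n-m-k)-(D_0+\dots+D_{k-1}),
\]
and we have $\delta'-\delta_k=D_k-k(m-1)-n=1$.
So it is enough to see that $F_{k-1}(X')$ is non-empty.
We have
\[
D_0+\dots+D_{k-1}=\sum_{i=1}^m\frac{k}{d_i}\binom{d_i+k-1}{k}\leq\frac k3D_k,
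\]
and hence $\delta'\geq k\big(\tfrac23D_k-m(k+1)-1\big)\geq 0$ by (\ref{eq:num}).
Moreover, (\ref{eq:num}) gives $n-m-1\geq 2(k-1)+m$.
These are the conditions (\ref{eq:DM}) for $X'$ and $j=k-1$.
\end{proof}

\begin{cor}\label{cor:threshold}
Let $k\geq 2$ and $d:=\min_id_i\geq 3$. Then we have
\[
D_k-k(m-1)\leq n_k(\bd)\leq D_k+D_{k-1}-1
\qquad\text{and}\qquad
\left|\frac{n_k(\bd)}{D_k}-1\right|<\frac{k}{d+k-1}.
\]
\end{cor}

\begin{proof}
The lower bound is Proposition~\ref{prop:example}, and the upper bound is Theorem~\ref{thm:dim} with $s=-1$.
Since $k(m-1)<D_{k-1}$, they imply
\[
|n_k(\bd)-D_k|<D_{k-1}=\sum_{i=1}^m\frac{k}{d_i+k-1}\binom{d_i+k-1}{k}\leq\frac{k}{d+k-1}\,D_k. \qedhere
\]
\end{proof}

\end{document}
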